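# A proof of Hjorth's conjecture on actions of the homeomorphism group of the interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruin and Vejnar proved that conjugacy of continuous interval maps is classifiable by countable structures. This is a special case of Hjorth's conjecture that the same holds for every orbit equivalence relation induced by the homeomorphism group of the interval. We prove the full conjecture, and its analogue for the line, the circle and all finite graphs. In particular, these homeomorphism groups have no turbulent actions. We also answer a question of Bruin and Vejnar on closed relations on the interval.

## 1. Introduction

Let $I=[0,1]$. An equivalence relation on a standard Borel space is *classifiable by countable structures* if it is Borel reducible to isomorphism of countable structures in a countable language. Equivalently, it is Borel reducible to $E_{S_\infty}$, the isomorphism relation of countable graphs. Hjorth conjectured that every orbit equivalence relation induced by a continuous action of $\mathrm{Homeo}(I)$ on a Polish space has this property [Hj, Conjecture 10.6].

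### Previous results

The known results concern particular actions.

- Hjorth showed that conjugacy of interval homeomorphisms, and equivalence of closed subsets of $I$ under homeomorphisms of $I$, are Borel bireducible with $E_{S_\infty}$ [Hj, §4.2]; see also [CG]. He also showed that conjugacy of homeomorphisms of $I^2$ is not classifiable by countable structures [Hj, §4.3].
- Bruin and Vejnar [BV] proved that conjugacy of continuous maps $I\to I$ is Borel bireducible with $E_{S_\infty}$, and indicated the same for the circle. They asked whether conjugacy of closed binary relations on $I$ is classifiable by countable structures.
- Brum, Gilabert Vio and Matte Bon [BGM] proved that semiconjugacy of cocompact actions of a countable group on $\mathbb R$ is essentially countable. This covers conjugacy of minimal actions.

In the other direction, some dense non-closed subgroups of the group of increasing homeomorphisms induce relations that are not classifiable by countable structures [HV]. To my knowledge, both Hjorth's conjecture and the question from [BV] have remained open.

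### New results

**Theorem A.** *Let $G=\mathrm{Homeo}_+(I)$ be the group of increasing homeomorphisms of $I$. The orbit equivalence relation of every Borel action of $G$ on a standard Borel space is classifiable by countable structures.*

The orbit equivalence relation is not assumed to be Borel.

**Corollary B.** *The same holds for every closed subgroup of $\mathrm{Homeo}(Y)$, where $Y$ is the interval, the line, the circle or any finite topological graph. In particular, Hjorth's conjecture is true, and none of these groups has a turbulent action.*

**Corollary C.** *The following are Borel bireducible with $E_{S_\infty}$:*

1. *conjugacy of closed $n$-ary relations on $I$, for each $n\ge2$;*
2. *simultaneous conjugacy of sequences of continuous maps $I\to I$.*

*Conjugacy of continuous self-maps of a finite graph is classifiable by countable structures. So is conjugacy of arbitrary actions of a countable group by homeomorphisms of the line or the circle.*

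**Corollary D.** *If $H$ is a closed subgroup of $\mathrm{Homeo}_+(I)$, then the points whose $H$-orbit is countable or nonmeager are dense in $I$.*

### Outline and credits

To a point $x$ of a $G$-space and a finite set $P\subseteq I$ we attach a canonical countable set $\operatorname{acl}(P)\subseteq I$. On intervals that miss this set, definable functions are continuous and monotone up to a meager set. They give rise to groups acting freely on intervals (§3). These actions may have exceptional minimal sets of Denjoy type, but adding a generic parameter creates no new ones (§4). A back-and-forth argument then shows that the stabilizer of $x$ and $P$ is generically transitive on each remaining interval (§5). This yields a countable tree that is a complete invariant (§6).

The use of a canonical countable set of exceptional points, such as local extrema, comes from [BV]. Algebraic closure and the monotonicity lemma are modelled on o-minimality [PS]. The tree of tuples in §6 is in the style of Friedman and Stanley [FS].

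### Conventions

An *interval* is a nonempty open interval $(u,v)\subseteq I$, and a *box* is a product of intervals. The quantifiers $\exists^*$ and $\forall^*$ mean "for nonmeager many" and "for comeager many". We use the following results from [Ke].

- The Kuratowski–Ulam theorem (8.41). In particular, an arbitrary set with nonmeager many nonmeager sections is nonmeager.
- The quantifiers $\exists^*$ and $\forall^*$ preserve Borel sets (16.1).
- A Borel set with countable sections is a countable union of Borel graphs (18.10).
- A Borel set with nonmeager sections has a Borel uniformization (18.6).
- A Borel set with open sections is a countable union of sets $A\times U$ with $A$ Borel and $U$ basic open (28.7).
- A Borel set with compact sections defines a Borel map into the hyperspace of compact sets (28.8).

By [BK, Theorem 5.2.1], it suffices to prove Theorem A for a continuous action of $G$ on a Polish space $X$. Fix such an action, and let $G$ act diagonally on each $X\times I^n$.

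## 2. Terms, algebraic closure and branches

For each $n\ge0$ fix a countable base of $X\times I^n$. The sets $G\cdot U$, with $U$ in this base, are the *basic relations*. Two points of $X\times I^n$ *have the same type* if they lie in the same basic relations. They then lie in the same invariant open sets and have the same orbit closure.

**Lemma 2.1.** *Let $(a_i)$ and $(b_i)$ be dense sequences in $I$. Suppose that $(x,a_1,\dots,a_n)$ and $(y,b_1,\dots,b_n)$ have the same type for every $n$. Then some $g\in G$ satisfies $gx=y$ and $ga_i=b_i$ for all $i$.*

*Proof.* The conditions $a_i<a_j$, $a_i>0$ and $a_i<1$ are open and invariant. Hence $a_i\mapsto b_i$ extends to some $g\in G$. The points $(gx,b_1,\dots,b_n)$ and $(y,b_1,\dots,b_n)$ have the same orbit closure for every $n$. So there are $h_n\in G$ with $h_ngx\to y$ and $h_nb_i\to b_i$ for each $i$. By monotonicity, $h_n\to\mathrm{id}$ uniformly. Thus $gx=y$. ∎

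For $S\subseteq I$ define the essential supremum
$$\operatorname{es}S=\min\{w\in I: S\cap(w,1]\text{ is meager}\}.$$
Let $\mathcal F$ be the smallest family of functions $X\times I^n\to I$, $n\ge 0$, with the properties below. A set is called a *relation* if its indicator function is in $\mathcal F$.

- **(T1)** $\mathcal F$ contains the constants $0,1$, the coordinate functions $a_i$, and the indicators of $\{a_1<a_2\}$ and of the basic relations. It is closed under composition in the $I$-variables.
- **(T2)** Relations are closed under finite Boolean operations and under $\exists^*$ applied to $I$-variables.
- **(T3)** If $R$ is a relation, then $(x,\bar a)\mapsto\operatorname{es}\{t:R(x,\bar a,t)\}$ is in $\mathcal F$.
- **(T4)** If $R(x,\bar a,\bar y)$ is a relation all of whose sections $R_{x,\bar a}$ are open, then "$\bar y$ and $\bar y'$ lie in the same component of $R_{x,\bar a}$" is a relation.

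The family $\mathcal F$ is countable. Its members are equivariant, that is, $F(gx,g\bar a)=gF(x,\bar a)$, because $G$ preserves $0$, $1$, order, category and connectedness.

They are also Borel. For (T4), write $R=\bigcup_k A_k\times U_k$ with $A_k$ Borel and $U_k$ open and connected. Two points lie in the same component of $R_{x,\bar a}$ exactly when they are joined by a finite chain of sets $U_k$ with $(x,\bar a)\in A_k$.

The essential infimum of $S$ is $\operatorname{es}\{w:S\cap[0,w)\text{ is meager}\}$. So every argument below has a version with left and right exchanged.

**Fix $x\in X$ and suppress it from the notation.** The letters $P,Q$ denote finite subsets of $I$, and $Pb$ means $P\cup\{b\}$. A tuple used as a parameter set stands for its set of entries. A *$P$-term* is obtained from a member of $\mathcal F$ by fixing $x$ and substituting elements of $P$ for some variables. Dummy variables are allowed.

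**Definition.** A point $c$ belongs to $\operatorname{acl}(P)$ if some $P$-term $F$ satisfies
$$\exists^*\bar e\quad F(\bar e)=c.$$
A Borel function $f:B\to I$ on an interval $B$ is *$P$-definable* if some $P$-term $F$ satisfies
$$\exists^*\bar e\ \ \forall^*t\in B\quad F(t,\bar e)=f(t).$$
In both cases, the tuples $\bar e$ with the stated property are called *witnesses*.

The set $\operatorname{acl}(P)$ contains $P\cup\{0,1\}$. It is countable, since a Borel function on $I^m$ has only countably many nonmeager level sets.

A product of nonmeager sets is nonmeager. This gives the following principle, which we use throughout.

> **(S)** Build a $P$-term from terms defining finitely many $P$-definable functions and points of $\operatorname{acl}(P)$, each with its own witness variables, and from auxiliary variables $\bar w$. Suppose that it has the same value $c$ for all choices of witnesses and all $\bar w$ in a fixed nonmeager set. Then $c\in\operatorname{acl}(P)$. If instead it has a further variable $t$ and always gives the same function on $B$ up to a meager set, then that function is $P$-definable.

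In particular, if $Q\subseteq\operatorname{acl}(P)$, then $\operatorname{acl}(Q)\subseteq\operatorname{acl}(P)$ and every $Q$-definable function is $P$-definable. Consequently the branches, gaps, cells, good points and generic points defined below depend on $P$ only through $\operatorname{acl}(P)$.

For a $P$-term $F(t,\bar e)$, consider the $P$-term
$$F^\sharp(t,\bar e)=\operatorname{es}\{y:\ \forall^*u,v\ (u<t<v\Rightarrow\exists^*s\in(u,v)\ F(s,\bar e)>y)\}.$$
If $F$ defines $f$ on $B$ and $\bar e$ is a witness, then for $t\in B$ this is the upper limit of $f$ at $t$ modulo meager sets. It does not depend on the witness, and it equals $f(t)$ if $f$ is continuous. So for continuous $f$ we may always assume that $F(t,\bar e)=f(t)$ for *all* $t\in B$ and all witnesses used.

A *$P$-branch* on an interval $B$ is a continuous function $B\to I$ that is $P$-definable on some interval around each point of $B$.

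**Lemma 2.2.**

(a) *The identity and the constants in $\operatorname{acl}(P)$ are $P$-branches. So are compositions of $P$-branches and inverses of strictly monotone $P$-branches. If $f$ is a $P$-branch, then $f(t)\in\operatorname{acl}(Pt)$ for every $t$ in its domain.*

(b) *If $f,h$ are $P$-branches on $B$, then every endpoint in $B$ of a component of $\{f\ne h\}$ belongs to $\operatorname{acl}(P)$.*

*Proof.* (a) Only the assertion about inverses needs an argument. If $f$ is increasing, then
$$f^{-1}(y)=\operatorname{es}\{t\in(u,v):f(t)<y\}\quad\text{whenever } f(u)<y<f(v).$$
Apply (S) locally, with auxiliary variables $u,v$. The decreasing case is similar.

(b) Say the point $z$ is a right endpoint and $f<h$ immediately to its left. Shrink $B$ around $z$ so that $f,h$ are given on $B$ by terms $F,H$. With witness variables suppressed, the relation
$$\exists^*u,v,y\ \big[u<t<v\ \wedge\ \forall^*s\in(u,v)\ \ F(s)<y<H(s)\big]$$
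defines an open set of $t$ for all values of $x$ and of the parameters. For witnesses, its trace on $B$ is $\{f<h\}$. So $z$ is the supremum of the component containing $w$, for every $w$ slightly to the left of $z$. Apply (T4), (T3) and (S). ∎

## 3. The structure of gaps

An interval is *$P$-free* if it is disjoint from $\operatorname{acl}(P)$. A *$P$-gap* is a maximal $P$-free interval, that is, a component of $I\setminus\overline{\operatorname{acl}(P)}$.

**Lemma 3.1 (monotonicity).** *A $P$-definable function $f$ on a $P$-free interval $B$ agrees on a comeager set with a weakly monotone $P$-branch.*

*Proof.* Choose a comeager set $C\subseteq B$ such that $f|C$ is continuous. For $u<v$ in $B$ put
$$M(u,v)=\sup f(C\cap(u,v))=\operatorname{es}\{y:\exists^*t\in(u,v)\ f(t)>y\}.$$
Suppose that $r<s<t$ lie in $C$ and that $f(r),f(t)<\lambda<f(s)$ for some $\lambda$. Choose $\eta>0$ so that the $\eta$-neighbourhoods of $r$ and $t$ lie in $B$ and $f<\lambda$ on their intersections with $C$. For $u\in(r-\eta,r)$ and $v\in(t,t+\eta)$ we have $M(u,v)=M(r,t)>\lambda$. The set
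$$\{w\in(u,v):M(u,w)<M(u,v)\}$$
is an initial segment of $(u,v)$ that contains $(u,r+\eta)$ and omits $t$. For $w>r$, membership is equivalent to $M(r,w)<M(r,t)$. So its supremum is a point of $B$ that does not depend on $u,v$. By (S) this point is in $\operatorname{acl}(P)$, a contradiction.

Similarly, $f(s)<f(r),f(t)$ is impossible. So $f(s)$ lies weakly between $f(r)$ and $f(t)$ for all $r<s<t$ in $C$. Hence $f|C$ is weakly monotone, say nondecreasing.

Suppose that $f|C$ has a jump at $z\in B$. Then $z=\operatorname{es}\{t\in(u,v):f(t)<y\}$ for all $u<z<v$ in $B$ and all $y$ strictly inside the jump. Again (S) gives $z\in\operatorname{acl}(P)$, a contradiction. Thus $f|C$ extends continuously to $B$, and the extension is $P$-definable. ∎

**Lemma 3.2.** *On a $P$-free interval, two $P$-branches that agree at one point are equal. Every $P$-branch on such an interval is either strictly monotone or constant with value in $\operatorname{acl}(P)$.*

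*Proof.* The first assertion follows from Lemma 2.2(b). If a branch is constant on a subinterval, its value there is in $\operatorname{acl}(P)$ by (S), so the branch is constant by the first assertion. Otherwise it is locally strictly monotone by Lemma 3.1, and hence strictly monotone. ∎

The next lemma will allow us to continue a branch across a whole gap.

**Lemma 3.3.** *Let $O=R_{x,\bar p}\subseteq I\times I^m$, where $R$ is a relation as in (T4) and $\bar p$ is a tuple from $P$. If $J$ is $P$-free, then every component of $O\cap(J\times I^m)$ projects onto $J$.*

*Proof.* Write $y_0$ for the first coordinate of $\bar y$, and put $O_w=\{\bar y\in O:y_0>w\}$.

Let $u<u'$ be in $J$. We claim that points $\bar y,\bar y'\in O_{u'}$ that are connected in $O_u$ are also connected in $O_{u'}$. Otherwise
$$\sup\{w:\bar y,\bar y'\text{ lie in one component of }O_w\}$$
belongs to $[u,u']$. This number is unchanged when $\bar y,\bar y'$ vary in their components of $O_{u'}$, which are open. By (T4), (T3) and (S), it is in $\operatorname{acl}(P)$. This contradiction proves the claim.

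Now take $\bar y\in O$ with $y_0\in J$, and take $w\in J$ with $w<y_0$. Let $s>y_0$ be the supremum of the first coordinate on the component of $\bar y$ in $O_w$. It is given by the term
$$\operatorname{es}\{t:\exists^*\bar e\ \ (t,\bar e)\text{ and }\bar y\text{ lie in one component of }O_w\}.$$
By the claim, $s$ is unchanged under small changes of $w$ and $\bar y$. So $s\in\operatorname{acl}(P)$, and therefore $s\ge\sup J$.

Thus, for each $v\in J$ with $v>y_0$, some path in $O_w$ starting at $\bar y$ reaches first coordinate $v$. Stopped at the first such time, it lies in $J\times I^m$. The argument for $v<y_0$ is symmetric. ∎

Let $F(t,\bar e)$ be a $P$-term. Call a box $B\times E\subseteq I\times I^m$ *flat for $F$* if
$$\forall^*(t,\bar e,\bar e')\in B\times E\times E\qquad F(t,\bar e)=F(t,\bar e').$$
By Kuratowski–Ulam, there is then a Borel function $h_{F,B,E}$ on $B$ such that $F(t,\bar e)=h_{F,B,E}(t)$ on a comeager subset of $B\times E$. This function is $P$-definable and unique up to a meager set. We have:

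> **(†)** For comeager many $b\in I$, every element of $\operatorname{acl}(Pb)$ equals $h_{F,B,E}(b)$ for some $P$-term $F$ and some rational flat box $B\times E$ with $b\in B$.

Indeed, every element of $\operatorname{acl}(Pb)$ is the value of some $F(b,\cdot)$ on a comeager subset of a rational box $E$. For fixed $F$ and $E$, the set of $b$ for which $F(b,\cdot)$ is constant on a comeager subset of $E$ is Borel. Up to a meager set, it is the union of the rational intervals $B$ in which it is comeager. For these $B$, the box $B\times E$ is flat. There are only countably many triples $(F,B,E)$, so (†) follows.

For a $P$-gap $J$, let $\Phi_P(J)$ be the set of $P$-branches on $J$. For $t\in J$ put
$$\operatorname{Orb}_P(t)=\{f(t):f\in\Phi_P(J)\}\subseteq\operatorname{acl}(Pt).$$

**Proposition 3.4.** *Let $J$ be a $P$-gap.*

(a) *$\Phi_P(J)$ is countable, and $\operatorname{acl}(Pb)=\operatorname{Orb}_P(b)$ for comeager many $b\in J$.*

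(b) *Every $P$-branch on a subinterval of $J$ extends to a member of $\Phi_P(J)$.*

(c) *Every nonconstant member of $\Phi_P(J)$ is a homeomorphism onto a $P$-gap.*

*Proof.* (a) Fix $t\in J$. A branch on $J$ is determined by its value at $t$, which lies in the countable set $\operatorname{acl}(Pt)$. So $\Phi_P(J)$ is countable.

Fix a $P$-term $F$, and let $O$ be the union of its flat boxes. Sub-boxes of flat boxes are flat. So membership in $O$ is expressed by applying $\exists^*$ to the corners of a flat box containing the point. The resulting relation has open sections for all values of $x$ and the parameters, so Lemma 3.3 applies to $O$.

For a flat box with $B\subseteq J$, Lemma 3.1 gives a branch equal to $h_{F,B,E}$ on a comeager set. By Lemma 3.2, this branch has a unique maximal extension to a branch on a subinterval of $J$. Overlapping flat boxes give the same maximal extension. Hence so do all flat boxes in one component of $O\cap(J\times I^m)$. By Lemma 3.3, that extension is defined on all of $J$. Now apply (†).

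(b) Let $f$ be such a branch, and choose $b$ in its domain with $\operatorname{acl}(Pb)=\operatorname{Orb}_P(b)$. Then $f(b)=h(b)$ for some $h\in\Phi_P(J)$. By Lemma 3.2, $h$ extends $f$.

(c) Let $f\in\Phi_P(J)$ be nonconstant. Comparing $f$ with constant branches shows that the interval $f(J)$ is $P$-free. Let $J'$ be the gap containing it. By (b), $f^{-1}$ extends to a strictly monotone branch $h$ on $J'$. The interval $h(J')$ is $P$-free and contains $J$, so it equals $J$. Since $h$ is injective, $J'=f(J)$. ∎

Let $\Gamma_P(J)$ be the group of $P$-branches that map $J$ homeomorphically onto itself. By Lemma 3.2, it acts freely on $J$.

We use Hölder's theorem in the following standard form [Na, §2.2.4]. A group $\Gamma$ acting freely by homeomorphisms on an open interval $J$ is abelian. If it is neither trivial nor infinite cyclic, then there are a continuous nondecreasing surjection $\pi:J\to\mathbb R$ and an injective homomorphism $\tau:\Gamma\to\mathbb R$ with dense image such that
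$$\pi\circ\gamma=\pi+\tau(\gamma)\qquad(\gamma\in\Gamma).$$

If $\pi$ is injective, all orbits are dense. If it is not, call the action *exceptional*. In that case call the interiors of the nondegenerate fibres of $\pi$ *holes*, and let $K$ be the complement in $J$ of their union. The displayed formula gives the following facts.

- $K$ is nonempty and nowhere dense. It is the set of accumulation points in $J$ of each orbit.
- $\Gamma$ permutes the holes.
- The closure of a hole is a compact subset of $J$ with endpoints in $K$, and it meets each orbit at most once.

Call a $P$-gap $J$ *exceptional* if the action of $\Gamma_P(J)$ is exceptional, and write $K_P(J)$ for its set $K$. Put
$$Z(P)=\overline{\operatorname{acl}(P)}\ \cup\bigcup_{J\text{ exceptional}}K_P(J).$$
This set is closed. The components of its complement are called *$P$-cells*. They are the non-exceptional gaps and the holes of the exceptional gaps. A nonconstant branch between gaps conjugates their groups, so it maps cells onto cells.

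**Lemma 3.5.** *Let $P\subseteq Q$, and let $N$ be an exceptional $P$-gap. If $\operatorname{acl}(Q)$ meets $N$, then its closure contains $K_P(N)$. Otherwise $N$ is an exceptional $Q$-gap and $K_Q(N)=K_P(N)$. In particular, $Z(P)\subseteq Z(Q)$.*

*Proof.* The set $\operatorname{acl}(Q)\cap N$ is $\Gamma_P(N)$-invariant by Lemma 2.2(a). This proves the first assertion.

If this set is empty, then $N$ is a $Q$-gap. The group $\Gamma_Q(N)$ is abelian and contains $\Gamma_P(N)$, so it is not cyclic and it preserves $K_P(N)$. The $\Gamma_Q(N)$-orbit of a point of $K_P(N)$ therefore has accumulation set exactly $K_P(N)$ in $N$. ∎

**Lemma 3.6.** *For comeager many $b\in I$ the following holds:*

> $(*)_{P,b}$ *For every $P$-gap $N$, the set $\operatorname{acl}(Pb)\cap N$ is empty or is a single $\Gamma_P(N)$-orbit.*

*Proof.* For each of the countably many functions $h$ in (†), fix a comeager subset $C_h$ of its domain such that $h|C_h$ is continuous. Comeager many $b$ have these three properties: $b$ satisfies (†); $b\in C_h$ whenever $b\in\operatorname{dom}h$; and $\operatorname{acl}(Pb)=\operatorname{Orb}_P(b)$ if $b$ lies in a $P$-gap. Fix such a $b$.

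Suppose that $\operatorname{acl}(Pb)$ meets a $P$-gap $N$, say in the point $h(b)$ with $h=h_{F,B,E}$. Choose an interval $B'\subseteq B$ around $b$ such that $h(B'\cap C_h)$ lies in a compact set $L\subseteq N$. If $t\in B'\cap\operatorname{acl}(P)$, then $F^\sharp(t,\bar e)$ is the same point of $L$ for all witnesses $\bar e$. By (S), this point is in $\operatorname{acl}(P)$, which is impossible. So $B'$ is $P$-free, and $b$ lies in a $P$-gap $J$.

Any two points of $\operatorname{acl}(Pb)\cap N$ are therefore $f_1(b)$ and $f_2(b)$ for some nonconstant $f_1,f_2\in\Phi_P(J)$. By Proposition 3.4(c), $f_2f_1^{-1}\in\Gamma_P(N)$. Since $\operatorname{acl}(Pb)\cap N$ is $\Gamma_P(N)$-invariant, it is a single orbit. ∎

## 4. A generic parameter creates no new holes

We first check that our notions are Borel. In the next lemma $x$ varies, and $P$ is the set of entries of a variable tuple $\bar p$ of fixed length.

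**Lemma 4.1.** *The following conditions are Borel in all their variables, including $(x,\bar p)$:*

- *$c\in\operatorname{acl}(P)$;*
- *$t$ lies in a $P$-gap and $y\in\operatorname{Orb}_P(t)$;*
- *$(*)_{P,b}$;*
- *$z\in Z(P)$.*

*The compact sets $\overline{\operatorname{acl}(P)}$ and $Z(P)$ are Borel functions of $(x,\bar p)$.*

*Proof.* The first condition is Borel by its definition. Its sections are countable, so $\operatorname{acl}(P)$ has a Borel enumeration. Hence lying in a $P$-gap, and lying in the same $P$-gap, are Borel conditions.

A *chart* is a triple $\kappa=(F,B,E)$, where $F(x,\bar p,t,\bar e)\in\mathcal F$ and $B\times E$ is a rational box. There are countably many charts. Call $\kappa$ *valid* at $(x,\bar p)$ if $B$ is $P$-free and $B\times E$ is flat for $F(x,\bar p,\cdot,\cdot)$. Validity is a Borel condition. For a valid chart, $h_{F,B,E}$ has a continuous version $f_\kappa$ by Lemma 3.1, and
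$$f_\kappa(t)=y\iff\forall^*\bar e\in E\ \ F^\sharp(x,\bar p,t,\bar e)=y\qquad(t\in B).$$
So $f_\kappa(t)$ is Borel in $(x,\bar p,t)$.

Every $f_\kappa$ extends to its gap by Proposition 3.4(b). Conversely, near any point of a gap, a branch agrees with some $f_\kappa$. This is because its set of witnesses is Borel and nonmeager, hence comeager in a rational box. Thus a quantifier over germs of branches at a point of a gap is a countable quantifier over charts. This proves that the second condition is Borel.

Condition $(*)_{P,b}$ says that $c'\in\operatorname{Orb}_P(c)$ whenever $c,c'\in\operatorname{acl}(Pb)$ lie in the same $P$-gap. So it is Borel.

Finally, a point $z$ of a $P$-gap belongs to $Z(P)$ exactly when $z$ is an accumulation point of $\operatorname{Orb}_P(z)$ and some rational $q$ in the same gap is not an accumulation point of $\operatorname{Orb}_P(q)$. This is Borel. The last assertion follows from [Ke, 28.8]. ∎

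**Proposition 4.2.** *For comeager many $b\in I$,*
$$Z(Pb)=Z(P)\cup\overline{\operatorname{acl}(Pb)}.$$

*Proof.* The inclusion $\supseteq$ holds for every $b$ by Lemma 3.5. For the other inclusion, we show that for comeager many $b$, every exceptional $Pb$-gap is a $P$-gap with the same group.

Let $D$ be the set of pairs $(b,b')$ that satisfy both $(*)_{Pb,b'}$ and $(*)_{Pb',b}$. It is comeager by Lemmas 3.6 and 4.1 and Kuratowski–Ulam.

For rationals $q,q',r$, let $S(q,q',r)$ be the set of $b$ with the following properties:

- $q,q',r$ lie in one exceptional $Pb$-gap $N_b$;
- $q$ and $q'$ lie in holes $W_b$ and $W'_b$ of $N_b$, and $r\notin W_b$;
- some $\gamma_b\in\Gamma_{Pb}(N_b)$, necessarily unique, maps $W_b$ onto $W'_b$.

**Claim.** *If $b,b'\in S(q,q',r)$ and $(b,b')\in D$, then $W_b=W_{b'}$, and $\gamma_b=\gamma_{b'}$ on this interval.*

Put $A=\operatorname{acl}(Pbb')$. Suppose that $A$ misses $N_b$ but meets $N_{b'}$. Then $N_b$ is a $Pb'$-free interval containing $q$, and by Lemma 3.5 it misses $K_{Pb'}(N_{b'})$. So $N_b\subseteq W_{b'}$, which contradicts $r\in N_b\setminus W_{b'}$. By symmetry, $A$ either misses both gaps or meets both.

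If $A$ misses both, then both are the $Pbb'$-gap containing $q$, and they have the same holes by Lemma 3.5. If $A$ meets both, then it meets each of them in a single orbit. The holes of either gap are then components of $I\setminus A'$, where $A'$ is the set of accumulation points of $A$. In both cases $W_b=W_{b'}=:W$ and $W'_b=W'_{b'}$.

The maps $\gamma_b$ and $\gamma_{b'}$ are increasing $Pbb'$-branches on the interval $N_b\cap N_{b'}$, which contains $\overline W$. They agree at both endpoints of $W$. If they differed somewhere in $W$, Lemma 2.2(b) would give two points of $A$ in $\overline W$. But $A\cap N_b$ lies in one $\Gamma_{Pb}(N_b)$-orbit, which meets $\overline W$ at most once. This proves the claim.

Now fix $b$ such that the section $D_b$ is comeager and $b$ belongs to none of those sets $S(q,q',r)$ that are meager. Comeager many $b$ have these properties. Let $N$ be an exceptional $Pb$-gap, let $J\supseteq N$ be the $P$-gap containing it, and let $\gamma\in\Gamma_{Pb}(N)$.

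Choose a hole $W$ of $N$ and rationals $q\in W$, $q'\in\gamma(W)$ and $r\in N\setminus W$. Then $b\in S(q,q',r)$, so this set is nonmeager. By the claim, $\gamma|W$ is a $Pb'$-branch for nonmeager many $b'$.

It follows that $\gamma|W$ is a $P$-branch. Indeed, fix $t\in W$. By countability, there are a single $P$-term $F$ and a single rational interval $B$ with $t\in B\subseteq W$ such that
$$\exists^*b'\ \exists^*\bar e\ \forall^*s\in B\qquad F(s,b',\bar e)=\gamma(s).$$
So $\gamma|B$ is $P$-definable, with witnesses $(b',\bar e)$.

By Proposition 3.4, $\gamma|W$ extends to some $\tilde\gamma\in\Gamma_P(J)$. By Lemma 3.2 over $Pb$, we have $\tilde\gamma|N=\gamma$. Thus every element of $\Gamma_{Pb}(N)$ extends to an element of $\Gamma_P(J)$.

Take $\gamma\ne\mathrm{id}$. Any endpoint of $N$ lying in $J$ would be fixed by $\tilde\gamma$, which is impossible because $\Gamma_P(J)$ acts freely. Hence $N=J$ and $\Gamma_{Pb}(N)=\Gamma_P(J)$. ∎

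## 5. Homogeneity of cells

Call $b\in I$ *$P$-good* if it satisfies the following conditions.

- **(G1)** $Z(Pb)=Z(P)\cup\overline{\operatorname{acl}(Pb)}$.
- **(G2)** If $b$ lies in a $P$-gap, then $\operatorname{acl}(Pb)=\operatorname{Orb}_P(b)$.
- **(G3)** If $b$ lies in a $P$-gap $J$, then $b$ is not on the boundary of any of the open sets $\{t\in J:(x,\bar f(t))\in\Omega\}$, where $\bar f$ is a finite tuple from $\Phi_P(J)$ and $\Omega$ is a basic relation.

By Propositions 3.4 and 4.2, comeager many points are $P$-good.

Goodness is Borel in $(x,\bar p,b)$. For (G1) and (G2) this follows from Lemma 4.1. For (G3), use the charts from its proof, and note that $b$ is off the boundary of an open set $U$ exactly when $b\in U$ or some neighbourhood of $b$ contains no rational point of $U$.

Call $b$ *$P$-generic* if, for every $n\ge0$, it is $P\bar c$-good for comeager many $\bar c\in I^n$. This condition is also Borel. Taking $n=0$ shows that $P$-generic points are $P$-good. Kuratowski–Ulam gives:

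> **(‡)** Comeager many points are $P$-generic. If $b$ is $P$-generic, then $b$ is $Pc$-generic for comeager many $c$.

**Definition.** A *move* is a pair of tuples $(\bar f(b),\bar f(b'))$ such that, for some finite $P$:

- $b$ and $b'$ are $P$-generic points of an interval $W$ disjoint from $Z(P)$;
- $\bar f$ is a finite tuple of $P$-branches on $W$ that includes the identity and the constant function $p$ for each $p\in P$.

Let $\sim$ be the equivalence relation on finite tuples generated by moves.

The reverse of a move is a move. By Proposition 3.4(b), we may always enlarge $W$ to a $P$-cell. Note also that $\operatorname{acl}(\bar f(t))=\operatorname{acl}(Pt)$ for every $t\in W$.

**Lemma 5.1.** *If $\bar u\sim\bar v$, then $(x,\bar u)$ and $(x,\bar v)$ have the same type.*

*Proof.* Consider one move and one basic relation $\Omega$. The indicator function of the open set
$$U=\{t\in W:(x,\bar f(t))\in\Omega\}$$
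is $P$-definable near each point of $W$. By Lemma 3.1, each point has a neighbourhood in which $U$ is meager or comeager. Since $W$ is connected, $U$ is empty or dense in $W$. By (G3), $U$ contains neither of $b,b'$ in the first case and both in the second. ∎

Call $c$ *admissible over $\bar u$* if either $c\in\operatorname{acl}(\bar u)$, or $c$ is $\bar u$-generic and $c\notin Z(\bar u)$. The admissible points are dense in $I$, because $Z(\bar u)$ is nowhere dense in each $\bar u$-gap.

**Lemma 5.2 (extension).** *If $\bar u\sim\bar v$ and $c$ is admissible over $\bar u$, then there is $d$ admissible over $\bar v$ with $(\bar u,c)\sim(\bar v,d)$.*

*Proof.* It suffices to treat one move $\bar u=\bar f(b)$, $\bar v=\bar f(b')$, where $W$ is a $P$-cell.

If $c\in\operatorname{acl}(Pb)$, then by (G2) we have $c=h(b)$ for a $P$-branch $h$ on $W$. Append $h$ to $\bar f$ and take $d=h(b')$.

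Otherwise $c$ is $Pb$-generic and $c\notin Z(Pb)$. Let $V$ be the $P$-cell containing $c$. Let $\Psi$ be the set of $P$-branches that map $W$ homeomorphically onto $V$. Nonconstant branches map cells onto cells. So for $P$-good points $t\in W$ and $s\in V$, condition (G2) gives
$$\operatorname{acl}(Pt)\cap V=\{\psi(t):\psi\in\Psi\},\qquad \operatorname{acl}(Ps)\cap W=\{\psi^{-1}(s):\psi\in\Psi\}.\tag{1}$$

*Step 1. There is a connected open set $\Sigma\subseteq W\times V$ that contains $(b,c)$, projects onto $W$, and misses the graph of every $\psi\in\Psi$.*

If $\Psi=\emptyset$, take $\Sigma=W\times V$. Otherwise $\Psi=\Delta\psi_0$, where $\psi_0\in\Psi$ and $\Delta$ is the group of $P$-branches that map $V$ homeomorphically onto itself.

If $V$ is a hole, then $\Delta$ is trivial. If $V$ is a non-exceptional gap, then $\Delta=\Gamma_P(V)$. The orbit $\Delta\psi_0(b)$ is not dense in $V$, since $c\notin\overline{\operatorname{acl}(Pb)}$. So in either case $\Delta$ is trivial or infinite cyclic.

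If $\Delta$ is trivial, let $\Sigma$ be the part of $W\times V$ above or below the graph of $\psi_0$ that contains $(b,c)$. If $\Delta=\langle\delta\rangle$, let $\Sigma$ be the strip between the graphs of $\delta^j\psi_0$ and $\delta^{j+1}\psi_0$ that contains $(b,c)$.

*Step 2. Vertical and horizontal segments in $\Sigma$ give moves.*

Suppose that $t$ is $P$-good and that $C$ is an interval with $\{t\}\times C\subseteq\Sigma$. By (1) and (G1), $C$ misses $Z(Pt)$. Hence
$$(\bar f(t),s)\sim(\bar f(t),s')\qquad\text{for all $Pt$-generic }s,s'\in C.\tag{2}$$
This is a move over the parameter set $\bar f(t)$, whose algebraic closure is $\operatorname{acl}(Pt)$.

Similarly, suppose that $s$ is $P$-good and that $B$ is an interval with $B\times\{s\}\subseteq\Sigma$. By (1) and (G1), $B$ misses $Z(Ps)$. Hence
$$(\bar f(t),s)\sim(\bar f(t'),s)\qquad\text{for all $Ps$-generic }t,t'\in B.\tag{3}$$
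This is a move over $Ps$.

*Step 3. A staircase in $\Sigma$.*

Choose boxes $B_i\times C_i\subseteq\Sigma$, for $0\le i\le k$, such that consecutive boxes meet, $(b,c)\in B_0\times C_0$, and $b'\in B_k$. Put $t_0=b$ and $t_{k+1}=b'$. For $1\le i\le k$, choose a $P$-generic point $t_i\in B_{i-1}\cap B_i$. By (‡), for $0\le i\le k$ we can choose $s_i\in C_i$ such that

- $s_i$ is $P$-good, $Pt_i$-generic and $Pt_{i+1}$-generic;
- $t_i$ and $t_{i+1}$ are $Ps_i$-generic.

Apply (2) and (3) alternately, on the intervals $C_0$, $B_0$, $C_0\cup C_1$, $B_1$, and so on. This gives
$$(\bar f(b),c)\sim(\bar f(t_0),s_0)\sim(\bar f(t_1),s_0)\sim(\bar f(t_1),s_1)\sim\dots\sim(\bar f(b'),s_k).$$
The point $d=s_k$ is $Pb'$-generic, and it lies outside $Z(Pb')$ by Step 2. So it is admissible over $\bar v$. ∎

**Theorem 5.3.** *If $b,b'$ are $P$-generic points of the same $P$-cell, then some $g\in G$ fixes $x$, fixes $P$ pointwise, and maps $b$ to $b'$.*

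*Proof.* Let $\bar p$ enumerate $P$. Then $(\bar p,b)\sim(\bar p,b')$. Extend these tuples repeatedly by Lemma 5.2, alternating sides. Since admissible points are dense, we can make both resulting sequences meet every rational interval. Corresponding initial segments are $\sim$-equivalent from the starting tuples onwards. Lemmas 5.1 and 2.1 now give $g$. ∎

## 6. Proof of Theorem A

We now let $x$ vary. Admissibility is defined from the equivariant family $\mathcal F$ using only order, topology and category. It is therefore invariant: $c$ is admissible for $(x,\bar a)$ if and only if $gc$ is admissible for $(gx,g\bar a)$.

For each $n$, choose Borel functions $\sigma_{n,k}:X\times I^n\to I$, $k\in\mathbb N$, that list each of the following functions infinitely often:

- the functions in a Borel enumeration of $\operatorname{acl}(\bar a)$;
- for each rational interval $B$, a Borel function whose value is an $\bar a$-generic point of $B$ if $B\cap Z(\bar a)=\emptyset$, and is $0$ otherwise.

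Functions of the second kind exist by Lemma 4.1 and uniformization for Borel sets with nonmeager sections. For every $(x,\bar a)$ we have:

1. The points $\sigma_{n,k}(x,\bar a)$, $k\in\mathbb N$, are admissible and dense in $I$.
2. If $c$ is admissible, then $(x,\bar a,c)$ lies in the $G$-orbit of $(x,\bar a,\sigma_{n,k}(x,\bar a))$ for infinitely many $k$.

Property 2 is immediate for $c\in\operatorname{acl}(\bar a)$. Otherwise it follows from Theorem 5.3, applied to $c$ and the point chosen in a rational subinterval of its cell.

For $s\in\mathbb N^n$ define $\bar a^x_s\in I^n$ recursively. Let $\bar a^x_\emptyset$ be the empty tuple, and put
$$\bar a^x_{s^\frown k}=\big(\bar a^x_s,\ \sigma_{n,k}(x,\bar a^x_s)\big).$$
Let $T_x$ be the structure with universe $\mathbb N^{<\mathbb N}$, the extension order, and one unary predicate for each basic relation $\Omega\subseteq X\times I^n$, interpreted as
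$$\{s\in\mathbb N^n:(x,\bar a^x_s)\in\Omega\}.$$
The map $x\mapsto T_x$ is Borel. We show that $T_x\cong T_y$ if and only if $y\in Gx$.

Suppose that $y\in Gx$. We build an isomorphism level by level, matching $s$ with $t$ only if $(x,\bar a^x_s)$ and $(y,\bar a^y_t)$ lie in the same $G$-orbit. The roots can be matched. Suppose that $s$ and $t$ are matched. By invariance of admissibility and properties 1 and 2, the two sequences
$$\big(G\cdot(x,\bar a^x_{s^\frown k})\big)_{k\in\mathbb N}\qquad\text{and}\qquad\big(G\cdot(y,\bar a^y_{t^\frown k})\big)_{k\in\mathbb N}$$
list the same orbits, each infinitely often. So the children of $s$ can be matched bijectively with the children of $t$. The resulting tree isomorphism preserves the predicates, because basic relations are invariant.

Conversely, let $\theta:T_x\to T_y$ be an isomorphism. It maps the children of each node $s$ onto the children of $\theta(s)$. Use property 1 alternately for $x$ and for $y$ to choose an infinite path $s_0\subset s_1\subset\cdots$ through the tree such that both sequences $\bigcup_n\bar a^x_{s_n}$ and $\bigcup_n\bar a^y_{\theta(s_n)}$ meet every rational interval. Since $\theta$ preserves the predicates, $(x,\bar a^x_{s_n})$ and $(y,\bar a^y_{\theta(s_n)})$ have the same type for every $n$. By Lemma 2.1, $y\in Gx$. ∎

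## 7. Proofs of the corollaries

**Proof of Corollary B.** Say that a Polish group has property (C) if the orbit equivalence relations of all its Borel actions are classifiable by countable structures. This property is preserved in three ways.

- It passes to closed subgroups. By the Mackey–Hjorth theorem [Ga, Theorem 3.5.2], if $H$ is a closed subgroup of a Polish group $L$, then every Polish $H$-space embeds in a Polish $L$-space in which each $L$-orbit contains exactly one of the original $H$-orbits.
- It passes to images under continuous surjective homomorphisms, by pulling back the action.
- It passes from an open subgroup $H$ to the whole group $L$. Write $L=\bigcup_{i\in\mathbb N}Hg_i$, and let $x\mapsto M_x$ classify the $H$-orbits. Then $Lx=Ly$ exactly when $(M_{g_ix})_i$ and $(M_{g_iy})_i$ list the same isomorphism types. Assign to $x$ the disjoint union of infinitely many copies of each $M_{g_ix}$, with an equivalence relation marking the copies.

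Each finite power of $G$ is isomorphic to the stabilizer of a finite set in $G$. The group $\mathrm{Homeo}_+(S^1)$ is a continuous image of the centralizer of the unit translation, a closed subgroup of $\mathrm{Homeo}_+(\mathbb R)\cong G$. Hence every group $G^k\times\mathrm{Homeo}_+(S^1)^l$ is a continuous image of a closed subgroup of $G$. By Theorem A, it has (C).

For each space $Y$ in the statement, $\mathrm{Homeo}(Y)$ has an open subgroup of finite index of this form. It consists of the homeomorphisms that fix each point having no neighbourhood homeomorphic to $\mathbb R$, and that preserve each component of the remainder together with its orientation. So $\mathrm{Homeo}(Y)$ and its closed subgroups have (C).

Finally, the orbit equivalence relation of a turbulent action is never classifiable by countable structures [Hj, Corollary 3.19]. ∎

**Proof of Corollary C.** Each relation in the statement is induced by a continuous action on a Polish space of a group covered by Corollary B. This gives all the upper bounds.

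Conjugacy of interval maps is Borel bireducible with $E_{S_\infty}$ [BV]. It reduces to relation 1 by $f\mapsto\operatorname{graph}(f)\times I^{n-2}$, and to relation 2 by $f\mapsto(f,f,\dots)$. This gives the lower bounds. ∎

**Proof of Corollary D.** Take $X=G/H$, and let $x$ be the coset $H$, whose stabilizer is $H$. The set $\operatorname{acl}(\emptyset)$ is countable and $H$-invariant, so its points have countable orbits. By Theorem 5.3, every other point admissible over $\emptyset$ has an orbit that is comeager in its cell. The admissible points are dense. ∎
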